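# Minimum-Weight Steiner Triangulation is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Steiner triangulation of a planar point set $P$ is a triangulation of a finite superset of $P$. The *minimum-weight Steiner triangulation* (MWST) problem asks for one whose total edge length is as small as possible. We show that this problem is strongly NP-hard, even for points in general position. The number and the locations of the added points are unrestricted. The reduction starts from independent sets in cubic planar graphs and produces a perturbed triangular lattice in which some points are doubled. We certify that Steiner points cannot help on these instances by combining Euler's formula, applied to a random hexagonal tiling, with Weitzenböck's inequality. The proof needs no computer assistance.

## 1. Introduction

Let $P$ be a finite set of points in the plane. A *Steiner triangulation* of $P$ is a maximal plane straight-line graph $T$ on $P\cup S$, where $S$ is any finite set of additional *Steiner points*. Its *weight* $w(T)$ is the sum of its edge lengths. In the decision version of the MWST problem, we are given $P$ and a number $W$, and we ask whether some Steiner triangulation of $P$ has weight at most $W$.

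We prove that this problem is strongly NP-hard. The result holds whether or not Steiner points may lie outside the convex hull of $P$, and it holds under any bound on their number. With the bound zero, we get a proof by hand of the theorem of Mulzer and Rote [2008] that minimum-weight triangulation (MWT) is NP-hard.

### 1.1 Steiner Points

Adding vertices adds edges, but it can shorten the other edges by much more. Already for convex polygons, the weight can drop by a logarithmic factor [Eppstein 1994]. The optimum is also hard to describe. Bishop [2020] gave five points for which the infimum of the weights is not attained. Eppstein and Hadizadeh [2026] found a convex polygon that needs an interior Steiner point, refuting a conjecture from 1994. Traub [2015] studied the local configurations in which a Steiner point reduces the weight.

### 1.2 History of the MWST Problem

*Approximations.* Clarkson [1991] gave a logarithmic approximation for minimum-length Steiner triangulations. Eppstein [1994] obtained a constant factor for point sets and convex polygons by means of quadtrees. Cheng and Lee [2002] extended this to polygons with holes. For recent approximations without Steiner points, see Raghvendra and Wessels [2018] and Azizeddin et al. [2026].

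*Hardness.* The MWT problem was one of the open problems listed by Garey and Johnson [1979]. Mulzer and Rote settled it with gadgets that were verified by computer. Their analysis forces the gadget boundaries with the $\beta$-skeleton and then optimizes each piece by dynamic programming. Both steps need a fixed vertex set. To our knowledge, no hardness result was known when arbitrary Steiner points are allowed.

### 1.3 Our Methods and Results

We take the plan of the reduction from Mulzer and Rote. First, a geometric certificate fixes almost all of an optimal triangulation. The remaining freedom is confined to *wires*, which have different triangulations of equal weight, an effect discovered by Beirouti and Snoeyink [1998]. The construction is then cut at *terminals* into pieces, and the pieces are compared by their *reduced costs*.

The certificate and the pieces are new. The certificate (Theorem 5.1) is a lower bound for all Steiner triangulations of a perturbed lattice. It bounds length from below by the probability of being cut by a random partition, as in rounding algorithms for multiway cut [Călinescu et al. 2000]. Random grids and Euler's formula were used for approximating the MWT by Raghvendra and Wessels [2018]. We need a bound that loses nothing on the lattice, and we get it by adding an area term. The pieces are made of pairs of points that are so close together that all relevant triangulations are near the lattice.

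## 2. Overview of the Reduction

Let $u_j=(\cos\frac{j\pi}{3},\sin\frac{j\pi}{3})$, and let $\Lambda$ be the triangular lattice generated by $u_0$ and $u_1$. Let $\Delta$ be a regular hexagon with lattice vertices, sides parallel to the $u_j$, and side length $R\ge20$. The lattice points in $\Delta$ are the *sites*. Two sites at distance 1 are *neighbors* and form a *link*. If there are $n$ sites, then $b=6R$ of them lie on the boundary, and there are $m=3n-3-b$ links and $2n-2-b$ lattice triangles.

We declare $k$ sites to be *double*, and the others *single*. Double sites have distance at least 5 from the boundary of $\Delta$, and **no three double sites are mutual neighbors**. A *$\mu$-instance* consists of one point within distance $\mu$ of every single site and a *pair* of points within distance $\mu$ of every double site. Put
$$W_0=m+2k .$$

There are triangulations of weight about $W_0$. They follow the lattice, and every pair is the base of two thin triangles. Each thin triangle duplicates one link.

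In Sections 4 and 5, we show that any use of Steiner points costs noticeably more than $W_0$. What remains is to choose the duplicated links. Section 6 shows that these choices constrain each other when the line through one pair passes between the points of a neighboring pair. Sections 7 and 8 turn the constraints into gadgets.

All constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and $a_+=\max(a,0)$.

## 3. Independent Sets in Cubic Planar Graphs

Let $\operatorname{ind}(G)$ be the size of a largest independent set of a graph $G$. We use three known facts.

* Minimum vertex cover, and hence computing $\operatorname{ind}(G)$, is NP-hard for cubic planar graphs [Mohar 2001].
* Subdividing an edge twice increases $\operatorname{ind}(G)$ by exactly one [Poljak 1974].
* A planar graph with $v$ vertices and maximum degree at most 4 has a crossing-free orthogonal drawing on an $O(v)\times O(v)$ grid, computable in polynomial time [Valiant 1981].

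**Definition 3.1.** A *layout* of a cubic planar graph is a drawing along the links of $\Lambda$ in which every edge has one of its two banks marked *active*, subject to the following conditions.

1. A symmetry of $\Lambda$ brings each vertex into *standard position*. The vertex is then at $0$. Arm 1 leaves in direction $u_4$, and arm 2 in direction $u_2$. Arm 3 takes one step to $u_0$ and continues with a segment of length exactly 9 in direction $u_1$, the *stem*. The active bank of arm 1 faces the point $u_5$. The active banks of arms 2 and 3 face the point $u_1$.
2. Apart from these single steps, every edge consists of straight *segments* of length at least 9. Between consecutive segments, the direction changes by $60^\circ$.
3. Two segments have distance at least 4, unless they are consecutive or are first segments of arms of the same vertex.
4. For every edge, the number of its ends at an arm 2, plus the number of its odd-length segments other than stems, is even.

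**Proposition 3.2.** *Every cubic planar graph with $v$ vertices has a layout of diameter $O(v)$, which can be found in polynomial time.*

*Proof.* Join a new vertex to all vertices, orient the edges along Euler tours, and delete the new vertex. Every vertex now has out-degree 1 or 2. Let the left bank of each edge be active. In standard position, the active bank is on the left of arms 1 and 3 and on the right of arm 2, as seen from the vertex. So the standard position fits out-degree 2, and its mirror image fits out-degree 1. The two edges that are directed alike can be assigned to arms 1 and 3 so as to match the cyclic order in any drawing.

Take an orthogonal drawing, map its axes to $u_0$ and $u_1$, magnify it by a large constant, and cut off the acute corners. In a box of constant size around each vertex, connect the arms to the edges. There are finitely many cases. Each can be solved by disjoint curves, and hence by paths satisfying conditions 2 and 3 if the box is large enough.

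Finally, insert a trapezoidal detour with legs of length 9 or 10 into a long straight part of each edge. This lengthens the edge by 9 or 10, so one of the two choices satisfies condition 4. ∎

## 4. Geometric Validation Tools

We fix
$$\alpha=\tfrac{27}{40},\qquad \beta=1-\alpha=\tfrac{13}{40},\qquad
\varphi(t)=\begin{cases}t^2,&0\le t\le1,\\ (t-\alpha)/\beta,&t\ge1.\end{cases}$$
Since $\beta t^2-t+\alpha=(t-1)(\beta t-\alpha)$, we have $\varphi(t)\ge(t-\alpha)/\beta$ for all $t\geq 0$, and $\varphi(t)\ge t^2$ for $t\le2$. Also $\varphi(t)\ge t-t(1-t)_+$.

### 4.1 Random Hexagonal Tilings

The hexagon $H=\{y:|\langle y,u_j\rangle|\le\frac12,\ j=0,1,2\}$ has diameter $2/\sqrt3$ and perimeter $2\sqrt3$. Translate the tiling $H+\Lambda$ by a uniformly random vector from $H$. Almost surely, every *cell* contains exactly one lattice point. Two points with difference $v$ lie in the same cell with probability
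$$K(v)=\operatorname{area}(H\cap(H+v))/\operatorname{area}(H).$$
The function $K$ is Lipschitz and has the symmetries of $H$.

Let $v=(x,z/\sqrt3)$ with $0\le z\le x\le1$, and let $t=|v|$. Then $H\cap(H+v)$ is the intersection of three strips with a common center and with widths $1-x$, $1-\frac{x+z}2$, $1-\frac{x-z}2$. In the coordinates $\langle y,u_0\rangle,\langle y,u_1\rangle$, the area of $H$ is $\frac34$. The first two strips form a rectangle, and the third cuts off two triangles with legs $\frac12(1-x-z)_+$. Therefore
$$\begin{aligned}K(v)&=\tfrac43(1-x)\big(1-\tfrac{x+z}2\big)-\tfrac13(1-x-z)_+^2\\&=1-t^2-\tfrac43x(1-x)+\tfrac13(x+z-1)_+^2 .\end{aligned}\tag{1}$$

**Lemma 4.1.** *For every vector $v$,*
$$\psi(v):=|v|-\alpha\,(1-K(v))-\beta\,\varphi(|v|)\ \ge\ 0 .$$

*Proof.* For $t\ge1$, we have $\psi=\alpha K\geq 0$. Let $0<t<1$, and write $v$ as above, using symmetry. From (1) and $t^2-x^2=z^2/3$, we get
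$$\psi=A-\frac{z^2}{3}\cdot\frac{t+x-1}{t+x},\qquad A=\tfrac1{10}x(1-x)+\tfrac9{40}(x+z-1)_+^2 .$$
We may assume $t+x>1$. Since $z\le(1-x)+(x+z-1)_+$, the Cauchy–Schwarz inequality gives
$$z^2\le\Big(\frac{10(1-x)}x+\frac{40}9\Big)A .$$
It thus suffices to show that the factor in parentheses is at most $3(t+x)/(t+x-1)$. This is equivalent to $(90-77x)(t+x-1)\le27x$. As $t\le\frac76x$, it follows from $1001x^2-1470x+540\ge0$. This quadratic has discriminant $-1260$. ∎

### 4.2 The Area of Empty Triangles

The next lemma is needed only because triangles may extend beyond $\Delta$.

**Lemma 4.2.** *Let $Q$ be a convex subset of a triangle of perimeter $U$. If every point of $Q$ is within distance $\rho$ of the boundary of the triangle, then $\operatorname{area}(Q)\le\rho U/2$.*

*Proof.* Let $r$ be the inradius, so that the triangle has area $rU/2$. Let $d_1,d_2,d_3$ be the distances to the lines through its sides. We have $\min_i d_i\le\rho$ on $Q$. By the minimax theorem, some convex combination $f$ of the $d_i$ is at most $\rho$ on $Q$.

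The value of $f$ at the incenter is $r$. The incenter is a convex combination of the vertices with weights at most $\frac12$. Hence the two largest vertex values $a\le a'$ of $f$ satisfy $a+a'\ge2r$. Lowering the third value to $0$ only enlarges the set $\{f\le\rho\}$. The fraction of the triangle occupied by this set is then
$$\frac{\rho^2}{aa'}\quad(\rho\le a),\qquad 1-\frac{(a'-\rho)^2}{a'(a'-a)}\quad(a<\rho<a'),\qquad 1\quad(\rho\ge a').$$
In each case, it is at most $2\rho/(a+a')\le\rho/r$. In the middle case, use $(a'-\rho)^2/(a'-a)\ge a+a'-2\rho$. ∎

**Lemma 4.3.** *Let $P$ be a $\mu$-instance with $\mu\le1/200$. If a triangle $\tau$ with side lengths $t_1,t_2,t_3$ has no point of $P$ in its interior, then*
$$\varphi(t_1)+\varphi(t_2)+\varphi(t_3)\ge4\sqrt3\,\operatorname{area}(\tau\cap\Delta).$$

*Proof.* Let $U$ be the perimeter. If $U\le3$, then $\varphi(t_i)\ge t_i^2$, and the claim follows from the inequality $\sum t_i^2\ge4\sqrt3\operatorname{area}(\tau)$ of Weitzenböck [1919].

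In any case, $\sum\varphi(t_i)\ge(U-3\alpha)/\beta$. For $3\le U\le6$, this equals $3\varphi(U/3)\ge U^2/3$. The isoperimetric inequality for triangles gives $U^2/3\ge4\sqrt3\operatorname{area}(\tau)$.

For $U\ge6$, we have $(U-3\alpha)/\beta\ge2.03\,U$. Every point of $\Delta$ is within $\rho=1/\sqrt3+\mu<0.583$ of $P$. So Lemma 4.2 applies to $\tau\cap\Delta$ and gives $4\sqrt3\operatorname{area}(\tau\cap\Delta)\le2\sqrt3\rho U<2.03\,U$. ∎

### 4.3 Counting the Edges in a Cell

Let $T$ be a triangulation, and let $X\neq\emptyset$ be the set of its vertices in a convex cell. Let $e(X)$ be the number of edges of the induced graph $T[X]$, and put
$$h(X)=3|X|-3-e(X).$$
A vertex is *exposed* if it lies on the outer face of $T[X]$. All vertices on the boundary of $\operatorname{conv}X$ are exposed, and so are all vertices with a neighbor outside the cell.

**Lemma 4.4.** *If $|X|\ge2$, then $h(X)$ is at least the number of exposed vertices. If $|X|\ge3$, then $h(X)\ge3$.*

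*Proof.* Suppose that $T[X]$ has $c$ components and that the boundary walks of its outer face have total length $\ell$. Euler's formula gives $e(X)\le3|X|-3c-\ell$, so $h(X)\ge\ell+3(c-1)$. There are at most $\ell$ exposed vertices if $c=1$, and at most $\ell+c$ otherwise. The second claim is the bound $e(X)\le3|X|-6$. ∎

### 4.4 An Inequality for One Steiner Point

For $t=|v|<1$, let
$$D(v)=(1-t)(5-t)-5K(v),$$
and let $D(v)=0$ for $t\ge1$. This function will measure the loss in our lower bound when a thin triangle ends at a Steiner point. The following lemma shows that the single sites make up for the loss.

**Lemma 4.5.** *Suppose that $A\subset\Lambda$ contains no three mutual neighbors. Then every point $s$ satisfies*
$$\sum_{p\in A}D(s-p)_+\le2\sum_{q\in\Lambda\setminus A}K(s-q).$$

*Proof.* If $s\in\Lambda$, the left side vanishes. Otherwise, by symmetry, let $s=(x,z/\sqrt3)$ with $0\le z\le\xi:=\min(x,1-x)$. The only lattice points that can be closer than 1 to $s$ are $p=0$, $q=u_0$, $r=u_1$, and $r'=u_5$. We write $t_p,K_p,D_p$ for $|s-p|,K(s-p),D(s-p)$, and likewise for the other three points. Put $\omega=x(1-x)$.

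Formula (1) gives $K_p=1-t_p^2-\frac43\omega$, the same expression for $q$, and
$$K_r=\tfrac13(x+z)(1-x+z),\qquad K_{r'}=\tfrac13(x-z)(1-x-z).$$
Hence $K_r+K_{r'}=\frac23(\omega+z^2)$, and
$$D_p=\tfrac23\omega+2z^2-6(t_p-x)=\tfrac23\omega+2z^2\Big(1-\frac1{t_p+x}\Big)\le\tfrac23\omega+z^2.\tag{2}$$
The same holds for $q$, with $1-x$ in place of $x$.

*Case 1: $p,q\in A$.* Then $r,r'\notin A$, and the right side is at least $\frac43(\omega+z^2)$. By (2), this bounds each of $D_p$ and $D_q$. Moreover, $t_p+t_q\ge\sqrt{1+4z^2/3}\ge1+z^2/2$, so
$$D_p+D_q=\tfrac43\omega+4z^2-6(t_p+t_q-1)\le\tfrac43\omega+z^2 .$$

*Case 2: one of $p,q$ is not in $A$,* say $q$. The right side is at least
$$2K_q=\tfrac43\omega+2x^2-\tfrac23z^2 .$$
We have $1-t_r^2=3K_r-\frac43z^2$ and $(1-t)(5-t)=2(1-t^2)+3(1-t)^2$. Thus
$$D_r=K_r-\tfrac83z^2+3(1-t_r)^2,$$
and the same holds for $r'$ if $t_{r'}<1$. Projecting onto $u_1$ and $u_2$ shows that $1-t_r\le\frac12(\xi+z)$ and $1-t_{r'}\le\frac12(\xi-z)$. Therefore
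$$(D_r)_+\le K_r+\tfrac34(\xi+z)^2-\tfrac83z^2,\qquad (D_{r'})_+\le K_{r'}+\tfrac34(\xi-z)^2 ,$$
where both bounds are nonnegative because $z\le\xi$.

Let $\theta=2\big(1-\frac1{t_p+x}\big)_+\le1$. Adding (2), we get
$$(D_p)_++(D_r)_++(D_{r'})_+\le\tfrac43\omega+\tfrac32\xi^2+(\theta-\tfrac12)z^2 .$$
Since $z\le\xi$, it remains to check that $(\frac53+\theta)\xi^2\le2x^2$. If $x\le\frac6{11}$, then $t_p+x\le\frac{13}6x\le\frac{13}{11}$, so $\theta<\frac13$. If $x\ge\frac6{11}$, then $\xi\le\frac56x$, and $\frac83\cdot\frac{25}{36}<2$. ∎

## 5. Excluding Steiner Points

**Theorem 5.1.** *Let $P$ be a $\mu$-instance with $\mu\le1/200$. Every Steiner triangulation $T$ of $P$ with at least one Steiner point satisfies*
$$w(T)\ge W_0+\frac1{4000\,n}-O(n^2\mu).$$

*Proof.* We may assume that $w(T)\le W_0+1=O(n)$. Let $\mathcal C$ be the convex hull of $T$. It contains all points of $\Delta$ at distance at least $\mu$ from the boundary of $\Delta$. We regard edges as vectors, and we write $\sum_\partial$ for sums over the edges on the boundary of $\mathcal C$. Let $N$ be the number of edges whose ends lie in different cells of the random tiling. By the definition of $\psi$,
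$$w(T)=\alpha\,\mathbb E[N]+\beta\sum_e\varphi(|e|)+\sum_e\psi(e).\tag{3}$$

*Step 1: the last two terms.* A pair is *intact* if its points are joined in $T$. Let $k'$ be the number of pairs that are not intact. An intact pair lies in two triangles, whose third vertices are its *apexes*. A *threat* $(p,s)$ consists of a double site $p$ and an apex $s$ of its pair such that $s$ is a Steiner point and $t:=|s-p|<1$. There are at most $2k$ threats. Each has two edges of its own, from $s$ to the pair. Since $\psi$ is nonnegative and Lipschitz,
$$\sum_e\psi(e)\ge2\sum_{\text{threats}}\psi(s-p)-O(n\mu).\tag{4}$$

Now sum Lemma 4.3 over all triangles. The right sides add up to $3(2n-2-b)-O(n\mu)$. A triangle on an intact pair, with apex at distance $t$ from the site, has area $O(\mu(1+t))$. So it satisfies Lemma 4.3 with a surplus of at least $2\min(1,t^2)-O(\mu)$. An apex in $P$ has $t\ge1-\mu$.

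Interior edges are counted twice in this sum. The boundary edges are counted once, and they satisfy $\sum_\partial\varphi(|e|)\ge b-\sum_\partial|e|(1-|e|)_+-O(\mu)$. Together,
$$\sum_e\varphi(|e|)\ge W_0-2k'-\sum_{\text{threats}}(1-t^2)-\tfrac12\sum\nolimits_\partial|e|(1-|e|)_+-O(n\mu).\tag{5}$$

For $|e|\le1$, Lemma 4.1 gives $\alpha K(e)\ge(1-|e|)(\alpha-\beta|e|)\ge(1-|e|)(\alpha-\beta)$. Hence, for every edge,
$$\tfrac\beta2|e|(1-|e|)_+\le\tfrac13|e|K(e).\tag{6}$$

*Step 2: the cut edges.* Call the tiling *good* if every point of $P$ lies in the same cell as its site. This fails with probability $O(n\mu)$.

Fix a good tiling. A *class* $X$ is the nonempty set of vertices in a cell. Let $b(X)$ be the number of its vertices on the boundary of $\mathcal C$. Let $L(X)$ be the total length of the boundary edges of $\mathcal C$ with both ends in $X$. Put
$$g(X)=3+h(X)-b(X)-\begin{cases}5&\text{if the cell contains a double site,}\\3&\text{if it contains an interior single site,}\\2&\text{if it contains a boundary site,}\\0&\text{if it contains no site.}\end{cases}$$
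The triangulation has $\sum_X(3|X|-b(X))-3$ edges. The numbers in the last term of $g$ add up to $3n-b+2k=W_0+3$. Therefore
$$N=W_0+\sum_Xg(X).\tag{7}$$

A class without Steiner points has $g(X)\ge0$ and $L(X)=0$. We claim that every other class satisfies
$$\alpha g(X)-\tfrac13L(X)\ge\tfrac16 .\tag{8}$$
If the cell contains no site, then $g(X)\ge2$ by Lemma 4.4. Also $L(X)\le2\sqrt3$, since the edges in question lie on the boundary of a convex subset of the cell. This gives (8).

Suppose that the cell contains a site $q$. It suffices to show $g(X)\ge1$ and $L(X)<1.45$.

* If $q$ is double, then $b(X)=0$ and $h(X)\ge3$.
* If $q$ is a boundary site, then $h(X)\ge b(X)$ by Lemma 4.4.
* If $q$ is an interior single site, then $h(X)>b(X)$ unless all exposed vertices lie on the boundary of $\mathcal C$. In that case, the point of $P$ at $q$ would lie in the convex hull of vertices of $X$ at distance more than $0.85$ from it. Two of them would subtend an angle of at least $90^\circ$. Their distance would exceed $1.2$, which is more than the diameter of the cell.

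So $g(X)\ge1$ in all three cases.

To bound $L(X)$, let $o$ be the center of $\Delta$, and let $\nu$ be the outer unit normal of a boundary edge of $\mathcal C$ in the cell. Then
$$\langle\nu,q-o\rangle\ge\tfrac{\sqrt3}2R-\mu-\tfrac2{\sqrt3}\ge0.8R,\qquad |q-o|\le R .$$
So these edges project without overlap onto a line perpendicular to $q-o$, and each keeps at least $0.8$ of its length. Hence $L(X)\le(2/\sqrt3)/0.8<1.45$, and (8) follows.

*Step 3: combining the bounds.* Let
$$\Gamma=\mathbb E\Big[\mathbf 1_{\text{good}}\sum_X\big(\alpha g(X)-\tfrac13L(X)\big)\Big].$$
We have $\sum_\partial|e|K(e)=\mathbb E\sum_XL(X)$. Both $W_0$ and $\sum_XL(X)$ are $O(n)$, so the tilings that are not good cause an error of $O(n^2\mu)$. Inserting (4)–(7) into (3), we obtain
$$w(T)-W_0\ge\Gamma-2\beta k'-\sum_{\text{threats}}\big(\beta(1-t^2)-2\psi(s-p)\big)-O(n^2\mu).\tag{9}$$

*Step 4: paying for the threats.* Let $S'$ be the set of Steiner points that occur in threats. Classes that contain a pair or a point of $S'$ are far from the boundary of $\Delta$. Their cells contain interior sites, and they have $b(X)=L(X)=0$. For a good tiling, we observe the following.

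* The class of a pair that is not intact has $h(X)\ge3$, so $g(X)\ge1$.
* The class of an intact pair at $p$ has $g(X)\ge1$ as soon as it contains a Steiner point. So $g(X)$ is at least half the number of threats $(p,s)$ with $s\in X$.
* In the class of a single site, every point of $S'$ is exposed, because it is adjacent to a pair. So $g(X)\geq |X\cap S'|$ by Lemma 4.4.

All other classes contribute nonnegatively to $\Gamma$. A point $s$ lies in the cell of a site $q$ with probability $K(s-q)$. Hence
$$\Gamma\ge\alpha k'+\frac\alpha2\sum_{\text{threats}}K(s-p)+\alpha\sum_{s\in S'}\sum_{q\text{ single}}K(s-q)-O(n^2\mu).$$
Expanding the definitions gives, for $t=|v|<1$, the identity
$$\beta(1-t^2)-2\psi(v)-\frac\alpha2K(v)=\frac\alpha2D(v)-\frac{3\alpha-2}2(1-t)^2 .$$
We insert both formulas into (9) and apply Lemma 4.5 to every $s\in S'$, with $A$ the set of double sites. Since $\alpha-2\beta=3\alpha-2=\frac1{40}$, the result is
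$$w(T)-W_0\ge\frac{k'}{40}+\frac1{80}\sum_{\text{threats}}(1-t)^2-O(n^2\mu).\tag{10}$$

This proves the theorem if $k'\ge1$. It also does so if $\sum(1-t)\ge\frac15$, since then $\sum(1-t)^2\ge1/(50k)$.

In the remaining case, we use that some class contains a Steiner point. By (8), $\Gamma\ge\frac16-O(n\mu)$. Now (9) and $1-t^2\le2(1-t)$ give
$$w(T)-W_0\ge\tfrac16-\tfrac{2\beta}5-O(n^2\mu)>\tfrac1{30}-O(n^2\mu).\qquad∎$$

## 6. Pairs and Their Triangulations

From now on, $n$ is sufficiently large, which we ensure by enlarging $\Delta$. We use the scales
$$\delta=n^{-4},\qquad\eta=\delta^3,\qquad\gamma=\delta^4,\qquad\kappa=\delta^6,\qquad\varepsilon=\delta^8 .$$

A *placement* gives each site $p$ a *center* $c(p)$ within distance $3\delta$. It also gives each double site an *axis*, which is a line through $c(p)$ with unit direction $d_p$. A double site *aims* at a neighboring double site if its axis passes through the center of that neighbor. We require the following.

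* **(P1)** A boundary site at distance $x$ from a corner along a side of $\Delta$ is moved outward by $\kappa x(R-x)$.
* **(P2)** Of any two neighboring double sites, exactly one aims at the other.
* **(P3)** If a double site $p$ does not aim at its neighbor $q$, then $c(q)$ has distance $\Omega(\kappa)$ from the axis of $p$.

The point set $P$ contains $c(p)$ for each single site and $p^\pm=c(p)\pm\varepsilon d_p$ for each double site. By (P1), the convex hull of $P$ has $b$ vertices. If $p$ aims at $q$, then $q^+$ and $q^-$ lie on opposite sides of the axis of $p$, at distance $\Omega(\varepsilon\kappa)$. If $p$ does not aim at its neighbor $q$, then all points of $q$ lie on the same side.

These properties, taken for the line $p^-p^+$, survive when the points are moved by $O(\delta^{25})$. We use this freedom to round the points, one after the other, to a grid of width $\delta^{30}$, avoiding the $O(n^2)$ lines spanned by earlier points. The final set $P$ is an $O(\delta)$-instance with no three collinear points.

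### 6.1 Selections

The axis of a double site $p$ bounds two half-planes, the *sides* of $p$. The *options* of a side are the neighbors of $p$ that have a point in it. We order them by direction, from $d_p$ to $-d_p$. The *price* of option $q$ is $|c(p)-c(q)|$.

A *selection* chooses one option for every side, and its price is the sum of the chosen prices. A side of $p$ *offers* $p^+$ to all options up to the selected one, and it offers $p^-$ to all options from the selected one onward. Only the selected option is offered both points.

A selection is *feasible* if the following holds. Whenever $p$ aims at $q$ and a side $\sigma$ of $p$ selects $q$, the point of $q$ in $\sigma$ is offered to $p$.

If the side of $q$ that contains $p$ selects $r\ne p$, then the point offered to $p$ is separated from $c(r)$ by the axis of $p$. So feasibility can be restated as a rule.

> **Selection rule.** Let $p$ aim at $q$, and let the side of $q$ that contains $p$ select $r$. If $r=p$, both sides of $p$ may select $q$. Otherwise, only the side of $p$ that does not contain $c(r)$ may select $q$.

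Let $W_1$ be the sum of $|c(p)-c(q)|$ over all links.

**Lemma 6.1.** *Every feasible selection of price $\Pi$ yields a triangulation of $P$ of weight $W_1+\Pi+O(n\varepsilon)$. Conversely, every triangulation of $P$ of weight less than $W_0+\frac12$ has weight $W_1+\Pi+O(n\varepsilon)$, where $\Pi$ is the price of some feasible selection.*

*Proof.* Let $x$ and $y$ be points of two different options of a side of $p$, both lying in that side. If the option of $x$ comes first, then $p^-p^+xy$ is a convex quadrilateral. Thus:

$(*)$ The segments $p^-x$ and $p^+y$ cross if and only if the option of $x$ precedes the option of $y$.

Given a feasible selection, draw the following edges.

* Join the two points of each pair, and join neighboring single sites.
* Join each single site to the points that its double neighbors offer to it.
* If $p$ aims at $q$, say in direction $d_p$, join $p^+$ to the points of $q$ that are offered to $p$. For each side of $p$ that selects $q$, also join $p^-$ to the point of $q$ in that side.

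By feasibility, all edges between sites use only offered points. Edges of different links can cross only near a common double site, and $(*)$ excludes this. Two edges of the same link with four different ends are separated by the axis of the aiming site. So the graph is plane.

Each link carries one edge, plus one edge for every time it is selected. The graph therefore has $m+3k=3(n+k)-3-b$ edges. It is a triangulation of the stated weight.

Conversely, every triangulation of $P$ has $m+3k$ edges. An edge within a pair has length $O(\varepsilon)$, an edge between neighbors has length $1+O(\delta)$, and any other edge has length at least $\sqrt3-O(\delta)$. So if the weight is below $W_0+\frac12$, all pairs are intact and all other edges join neighbors.

Let each side select the site of the apex in that side. By $(*)$, a site $p$ that aims at $q$ can be joined only to the points of $q$ that are offered to it. Hence the selection is feasible.

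Besides the $2k$ triangles on the pairs, there are $2n-2-b$ triangles. Each has its vertices at the three corners of a lattice triangle. Two of them at the same lattice triangle would overlap, so every lattice triangle occurs exactly once. Adding up the perimeters gives the weight. ∎

## 7. Elementary Pieces

Take a layout of $G$ well inside $\Delta$. All sites on the layout are double. They have the following roles.

* At a vertex of $G$, in standard position, the site $0$ is a *fork* $F$, and the site $u_0$ is a *switch* $B$.
* Where an edge turns toward its active bank, the site is a *server*.
* Where an edge turns away from its active bank, the site is a *fork*. Its neighbor at $120^\circ$ from both segments is also made double and is called a *tip*. The fork and the tip form a *bend*.
* On a segment of even length, the inner sites are alternately *clients* and servers, beginning and ending with a client.
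* On a stem, the inner sites alternate in the same way, but begin with a server. The first three are called $M_1,C,M_2$.
* On any other segment of odd length, the inner sites begin with a client, followed by six sites $M_0,C_1,V,M_1,C_2,M_2$. After these, clients and servers alternate, beginning and ending with a client. The $M_i$ are servers, the $C_i$ are clients, and $V$ is a *relay*.

No three double sites are mutual neighbors. Figure 1 shows a vertex.

```
 arm 2             arm 3
    \               /
     C''    .     M1
       \         /
   .     F --- B
       /
     C'     Q
    /
 arm 1
```

*Figure 1. A vertex in standard position. The sites $C'$ and $C''$ are clients. The dots and $Q=u_5$ are single sites.*

### 7.1 The Placement

*Double sites.* A tip is moved toward its fork, to distance $1-8\gamma$. A switch gets the center $(1-8\gamma,-\eta)$ in standard position. All other ends of segments stay in place. On each segment, we first put the centers on the straight line between the two ends, at consecutive distances 1, with two exceptions.

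* The five links from $M_0$ to $M_2$ around a relay get lengths $1+\gamma,\ 1+2\gamma,\ 1-6\gamma,\ 1,\ 1+3\gamma$. These add up to 5.
* The links $BM_1$, $M_1C$, $CM_2$ of a stem get lengths $1-24\gamma,\ 1+\lambda-6\gamma,\ 1+\lambda+6\gamma$. The number $\lambda=\frac{\sqrt3}4\eta+O(\gamma)$ is determined by the total length.

Next, we bow each segment. If it has length $\ell$, a server or relay at distance $x$ from one end is moved by $\kappa x(\ell-x)$ away from the active bank. Each client is then moved, perpendicularly to the segment, onto the line through its two neighbors on the path. These moves are $O(\delta^5)$. Afterward, the path is straight at every client. At every server and relay, it turns toward the active bank by an angle $\Omega(\kappa)$.

*Axes.* Table I lists the axes. Both sides of a fork are *active*. For a tip, the side containing the fork is active. For every other double site, the side on the active bank is active. The remaining sides are *passive*. The table also names the *regular* options of the active sides.

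| Role | Axis | Regular options |
|---|---|---|
| client | aims at both path neighbors | the two path neighbors |
| server | parallel to the line through its path neighbors | the two path neighbors |
| relay | aims at $M_1$ | $C_1$ and $M_1$ |
| fork | aims at its tip or switch | that site, and the client in the given side |
| tip | perpendicular to the link to its fork | the two single sites next to the fork |
| switch | aims at $M_1$ | $M_1$, $Q$, and $F$ |

*Table I. Axes and regular options.*

*Single sites.* At a bend, the two single sites that are neighbors of both the fork and the tip are moved by $2\delta$ in the direction from the fork to the tip. By symmetry, they have the same price for the tip, namely $1-\delta+O(\delta^2)$. For the fork and the adjacent clients, their prices exceed $1+\delta/2$.

At a vertex, put $c(Q)$ on the axis of the switch, at distance $1-24\gamma$ from $c(B)$, and then move it by $\kappa$ into the active side of $B$. The direction of the stem is $u_1-\frac\eta9\big(\frac{\sqrt3}4,-\frac14\big)+O(\gamma)$. Therefore
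$$c(Q)=u_5+\tfrac\eta{36}\big(\sqrt3,\,-37\big)+O(\gamma).$$
Projecting this displacement onto $u_5$ and $u_0$, we see that the price of $Q$ exceeds $1+\eta/25$ both for $F$ and for the client $C'$ at $u_4$.

Consider any other single site that is an option of an active side. Its double neighbors occupy at most four consecutive directions, so they lie in a closed half-plane through it. (Four occur only at the site $u_1$ in Figure 1.) We move it by $\delta$, in a direction that makes an angle of at least $90^\circ$ with all these directions. For the site directly behind a fork, we choose a direction at $30^\circ$ to the lattice line through the site and the fork, so that the site leaves the axis. The centers of double sites are within $O(\eta)$ of their lattice positions. So all prices of the moved site are at least $1+\delta^2/3$.

The remaining interior sites stay in place. Conditions (P1)–(P3) hold by construction.

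### 7.2 Analysis of the Pieces

Call a selection *regular* if every active side selects a regular option.

**Lemma 7.1.** *Let $p$ aim at $q$, and suppose that the side $\tau$ of $q$ that contains $p$ selects a regular option.*

*(a) If $q$ is a server, a relay, or a fork, then the passive side of $p$ may select $q$. The active side of $p$ may select $q$ if and only if $\tau$ selects $p$.*

*(b) If $q$ is a tip, then exactly one side of the fork $p$ may select $q$. The two regular options of $\tau$ enable the two different sides.*

*(c) If $q$ is a switch, then in standard position, selecting $Q$ enables only the upper side of the fork, selecting $M_1$ enables only the lower side, and selecting $F$ enables both.*

*Proof.* We apply the selection rule. In (a), the other regular option of $\tau$ has its center in the active side of $p$. For a server or relay, this is because the path turns toward the active bank at $q$. For a fork, it is because the active banks of its clients face the tip or switch. In (b), the two regular options lie on opposite sides of the axis of the fork. In (c), $Q$ lies below that axis and $M_1$ above it. ∎

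A site that aims at $q$ never lies in a passive side of $q$. So the passive sides impose no constraints on other sides. By Lemma 7.1(a), they are unconstrained in a regular selection. We let each of them select a cheapest option and ignore them from now on.

## 8. Larger Gadgets

We divide the active sides into gadgets of three kinds.

* A *relay gadget* consists of $M_0,C_1,V,M_1,C_2,M_2$. Its *terminals* are $M_0$ and $M_2$.
* A *junction* consists of $F,B,M_1,C,M_2$ at a vertex of $G$. Terminal 1 is the lower side of $F$, terminal 2 is its upper side, and terminal 3 is $M_2$.
* A *wire* is a remaining stretch between two terminals. It begins and ends with a client, and its clients alternate with servers or bends.

A terminal is *open* if it selects the adjacent client of its wire, and *closed* otherwise.

In the following three lemmas, all selections are feasible and regular. The *cost* of an option is its price minus 1. We omit errors of $O(\delta^5)$ per side. We also omit the tips, whose two options have the same price. The *reduced cost* of a gadget is its total cost minus a constant, which is specified in each proof.

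### 8.1 The Wire

**Lemma 8.1.** *A wire has nonnegative reduced cost. The value $0$ is attainable if at least one of its two terminals is open. If both are closed, the reduced cost is at least $8\gamma$.*

*Proof.* All options cost $0$, except that a fork pays $-8\gamma$ for selecting its tip. By Lemma 7.1(b), at most one side of the fork can do so. We take the constant to be $-8\gamma$ times the number of bends.

Thus, at reduced cost $0$, each server and each bend selects exactly one of its two clients, and it can select either one. A bend can select both clients at reduced cost $8\gamma$.

By Lemma 7.1(a), each client must be selected by one of its neighbors, and nothing else is required. If there are $j$ clients, there are $j-1$ servers and bends. If a terminal is open, it takes care of the first client, and each server or bend selects the next one. If both terminals are closed, some bend must select two clients. ∎

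### 8.2 The Relay Gadget

**Lemma 8.2.** *A relay gadget has reduced cost at least $-8\gamma$, and at least $0$ unless both terminals are closed. The value $0$ is attainable with both terminals open, and $-8\gamma$ with both closed.*

*Proof.* We count in units of $\gamma$ and take the constant to be $4$. The five links cost $1,2,-6,0,3$.

Suppose that $V$ selects $C_1$. Then $M_0,C_1,V$ cost at least $0+2+2$ if $C_1$ selects $V$, and $1+1+2$ if $C_1$ selects $M_0$. Likewise, $M_1,C_2,M_2$ cost at least $0$ if $C_2$ selects $M_1$, and at least $-6+3+3$ if $C_2$ selects $M_2$. The total is at least $4$. It equals $4$, with both terminals open, when $C_1$ and $V$ select each other and so do $M_1$ and $C_2$.

Suppose that $V$ selects $M_1$. By Lemma 7.1(a), $M_1$ must select $V$. Then $C_1$ and $M_0$ must select each other, and so must $C_2$ and $M_2$. This selection is feasible. Both terminals are closed, and the total is $2(1-6+3)=-4$. ∎

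### 8.3 The Junction

**Lemma 8.3.** *A junction has reduced cost at least $-8\gamma$. Its reduced cost is at least $0$ unless terminal 2 is closed or both terminals 1 and 3 are closed. The value $0$ is attainable with no closed terminal. The value $-8\gamma$ is attainable with exactly terminal 2 closed, and also with exactly terminals 1 and 3 closed.*

*Proof.* Consider first the *tail* $M_1,C,M_2$. The client $C$ and one of the two servers must select each other. If this server is $M_1$, the tail costs at least $2(\lambda-6\gamma)$. If it is $M_2$, the tail costs at least $2(\lambda+6\gamma)-24\gamma$.

Both bounds equal $2\lambda-12\gamma$. The first is attained with terminal 3 open. The second is attained with $M_1$ selecting $B$. Whenever $M_1$ selects $B$, terminal 3 is closed.

Now consider $B$ and the two sides of $F$. A side of $F$ costs $0$ if it is open and $-8\gamma$ if it is closed. Lemma 7.1 gives the following possibilities.

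| $B$ selects | Cost of $B$ | Sides of $F$ that may close | Total |
|---|---|---|---|
| $Q$ | $-24\gamma$ | terminal 2 | $-24\gamma$, or $-32\gamma$ if terminal 2 closes |
| $M_1$ | $-24\gamma$ | terminal 1 | $-24\gamma$, or $-32\gamma$ if terminal 1 closes |
| $F$ | $-8\gamma$ | both | at least $-24\gamma$ |

The second row requires $M_1$ to select $B$, so terminal 3 is closed there. The first row can be combined with an open terminal 3. All claims follow with the constant $2\lambda-36\gamma$. ∎

### 8.4 Putting the Gadgets Together

Define a graph $G'$ as follows. Each junction contributes two adjacent vertices. One owns terminals 1 and 3, and the other owns terminal 2. Each relay gadget contributes one vertex, which owns both of its terminals. Each wire contributes an edge between the owners of its terminals.

Then $G'$ is a subdivision of $G$. By condition 4 of Definition 3.1, each edge is subdivided an even number of times. If there are $2j$ new vertices in total, then
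$$\operatorname{ind}(G')=\operatorname{ind}(G)+j .\tag{11}$$

Fix a feasible regular selection in which all terminals are open and all reduced costs are $0$. Call it the *idle* selection, and let $\Pi_0$ be its price.

**Proposition 8.4.** *The minimum price of a feasible selection is $\Pi_0-8\gamma\operatorname{ind}(G')+O(n\delta^5)$.*

*Proof.* We first show that a feasible selection that is not regular has price more than $\Pi_0$. No side can save more than $O(\eta)$ compared with the idle selection. By Section 7.1, every irregular option of an active side costs at least $\delta^2/4$ more than the idle choice, except for $Q$ as an option of $F$ or $C'$. Since $\delta^2\gg n\eta$, we may assume that these exceptions are the only irregular choices.

Then the tail of every junction is regular, and the bound $2\lambda-12\gamma$ for it remains valid. No other side can save more than $O(\gamma)$. An irregular choice of $Q$ costs an extra $\eta/25\gg n\gamma$. This proves the claim.

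Now take a feasible regular selection. Let $I$ be the set of vertices of $G'$ all of whose terminals are closed. If both vertices of a junction qualify, keep only one of them. By Lemmas 8.1–8.3, the total reduced cost is at least
$$-8\gamma\,\big(|I|-e(I)\big),$$
where $e(I)$ is the number of edges of $G'$ within $I$. Deleting one end of each such edge leaves an independent set, so $|I|-e(I)\le\operatorname{ind}(G')$.

Conversely, let $I$ be independent in $G'$, and close exactly the terminals owned by $I$. Every wire has an open terminal. Lemmas 8.1–8.3 provide a feasible selection of total reduced cost $-8\gamma|I|$. ∎

## 9. The Reduction

**Theorem 9.1.** *Minimum-weight Steiner triangulation is strongly NP-hard, even if no three input points are collinear. This remains true under any restriction on the set of Steiner points that allows it to be empty.*

*Proof.* Given a cubic planar graph $G$ and an integer $i$, we construct the layout and the point set $P$ of Sections 6 and 7. The number $n$ of sites is polynomial in the size of $G$.

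The idle selection yields a triangulation of weight $W_0+O(n\delta)=W_0+O(n^{-3})$. By Theorem 5.1 with $\mu=O(\delta)$, every triangulation that uses a Steiner point has weight at least
$$W_0+\frac1{4000\,n}-O(n^{-2}),$$
which is larger. So the optimum is attained, and it uses no Steiner point. By Lemma 6.1, Proposition 8.4, and (11), its weight is
$$W_1+\Pi_0-8\gamma\,(\operatorname{ind}(G)+j)+O(n\delta^5).$$
The error term is $o(\gamma)$.

In polynomial time, we compute a multiple $W$ of $\delta^{30}$ within $\gamma$ of
$$W_1+\Pi_0-8\gamma\,(i+j)+4\gamma .$$
Then $P$ has a Steiner triangulation of weight at most $W$ if and only if $\operatorname{ind}(G)\ge i$. After scaling by $\delta^{-30}$, the number $W$ and all coordinates are integers bounded by a polynomial in $n$. ∎

## 10. Conclusion

### 10.1 Dimensions

The optimum on our instances is at most $5n$, and positive and negative instances differ by at least $7\gamma=7n^{-16}$. Hence it is NP-hard to approximate the MWST of a set $P$ within a factor of $1+|P|^{-17}$. In particular, there is no fully polynomial-time approximation scheme unless $\mathrm P=\mathrm{NP}$.

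We chose the scales so that each error term is visibly negligible, and we did not try to reduce the exponents. The constant $\alpha$ has much less room. Step 4 of Theorem 5.1 needs $\alpha>\frac23$, while Lemma 4.1 fails for $\alpha=0.7$.

### 10.2 Open Problems

We do not know whether the MWST problem is in NP. Besides the usual difficulty of comparing sums of square roots, one would have to control the number and the precision of the Steiner points. Bishop's example, in which the optimum is not attained, has three collinear points, and he asks whether this can also happen in general position.

Our construction needs many interior points. It therefore does not answer the question of Eppstein and Hadizadeh whether the MWST of a convex polygon is NP-hard to compute.
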